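# Coboundary expansion of uniformly random designs in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $d$-dimensional simplicial complex formed by $k$ independent, uniformly random Latin hypercubes or Steiner systems. Lubotzky and Meshulam proved that for large constant $k$ random Latin squares give a coboundary expander over $\mathbb F_2$, and conjectured the same in higher dimensions. We prove this conjecture. The expansion holds over all abelian groups simultaneously, and its constant is asymptotically best possible as $k$ grows. We also show that $k=d+2$ is exactly the number of designs needed for expansion up to a polynomially small additive error.

## 1. Introduction

### 1.1. Motivation

Bollobás [3] showed that a random $k$-regular graph has Cheeger constant close to $k/2$ when $k$ is large. Thus it expands essentially as well as the complete graph, once the degrees are taken into account.

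The corresponding notion for simplicial complexes is *coboundary expansion*, which arose in the work of Linial and Meshulam [16], Meshulam and Wallach [22] and Gromov [8]. Dotterrer and Kahle [5] asked for $d$-dimensional coboundary expanders in which the $(d-1)$-simplices have bounded degree. Lubotzky and Meshulam [18] found them for $d=2$: the union of $10^{11}$ uniformly random Latin squares is an expander over $\mathbb F_2$. They suggested that the theorem remains true for the same model in every dimension [18, Section 6, item 3].

Lubotzky, Luria and Rosenthal [17] obtained $\mathbb F_2$-expanders in every dimension from a different model. Their Steiner systems are produced by Keevash's randomised algorithm, and their proof analyses its greedy steps, so it does not apply to the uniform distribution. Bounded-degree $\mathbb F_2$-expanders have recently been constructed in every dimension [23]; that result does not concern random designs.

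Uniformly random designs are hard to analyse locally. There are now good local estimates for Latin squares [1], but in higher dimensions the main tool is the approximate enumeration of Linial and Luria [15] and Keevash [12, 13]. Its error factor is much larger than the number of possible links of a vertex. It therefore cannot exclude that a design has some badly behaved links, whereas an expander must have none.

In this paper we settle the problem for the uniform distribution, both for Latin hypercubes and for Steiner systems.

### 1.2. Model

Fix $d\ge2$. For $0\le m\le d$, let $X^m$ be one of the following complexes, the type being fixed throughout.

- *Latin type:* the complete $(m+1)$-partite complex with parts of size $n$.
- *Steiner type:* the $m$-skeleton of the simplex on $n+m$ vertices.

We call the simplices with $m+1$, $m$ and $m-1$ vertices *cells*, *walls* and *hinges*. Every wall lies in exactly $n$ cells. A *design* is a set of cells covering each wall exactly once, and a *partial design* covers each wall at most once. The designs are the $m$-dimensional Latin hypercubes of order $n$ or the Steiner systems $S(m,m+1,n+m)$, according to the type.

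Let $X:=X^d$, and let $L_1,\dots,L_k$ be independent, uniformly random designs in $X$. The complex $Y_k$ consists of the $(d-1)$-skeleton of $X$ and the cells of $L_1\cup\dots\cup L_k$. We identify such a complex with its set of cells.

Let $R$ be a non-trivial abelian group. A *cochain* on $X^m$ will mean an $R$-valued $(m-1)$-cochain of the augmented complex. We write $\|f\|$ for the number of walls in its support, $\|[f]\|$ for the minimum of $\|f+\delta\psi\|$ over all $\psi$, and $D(f)$ for the set of cells of $X^m$ on which $\delta f\ne0$. The *expansion* of a set $Y$ of cells of $X$ is
$$h(Y;R):=\min\left\{\frac{|D(f)\cap Y|}{\|[f]\|}:\ \|[f]\|>0\right\}.$$

### 1.3. Main results

We keep $k$ fixed and let $n\to\infty$ through the values for which $X$ has a design. An event holds *whp* if its probability tends to $1$.

**Theorem 1.1 (Expansion).** *For every $d\ge2$ and $\eta>0$ there is $k_0$ such that for each $k\ge k_0$, whp every non-trivial abelian group $R$ satisfies*
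$$(1-\eta)\frac kn\,h(X;R)\ \le\ h(Y_k;R)\ \le\ \frac kn\,h(X;R).$$

We have $h(X;R)\ge2^{-d-1}n$ by Lemma 2.1, so the Latin type with $R=\mathbb F_2$ gives the conjecture of Lubotzky and Meshulam. The upper bound holds for any $k$ designs. In the Steiner type $h(X;R)=(1+o(1))n/(d+1)$, so the expansion is asymptotically $k/(d+1)$. This is the analogue of the theorem of Bollobás.

**Corollary 1.2.** *If $k$ is large enough in terms of $d$, then whp $H_{d-1}(Y_k;\mathbb Z)=0$. If also $d\ge3$, then whp $Y_k$ is homotopy equivalent to a wedge of $d$-spheres.*

Our second theorem determines how many designs are needed when a small additive error is allowed.

**Theorem 1.3 (Critical number of designs).** *Let $d\ge2$.*

*(a) There are $\varepsilon,b>0$ such that whp every cochain $f$, over every abelian group, satisfies*
$$|D(f)\cap Y_{d+2}|\ge\varepsilon\|[f]\|-n^{d-b}.$$

*(b) For every $\varepsilon>0$ there is $\gamma>0$ with the following property. If $n$ is large and $Y$ is any union of $d+1$ designs, then some $\mathbb F_2$-cochain $f$ satisfies $|D(f)\cap Y|\le\varepsilon\|[f]\|-\gamma n^d$.*

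### 1.4. Proof techniques

We build on the method that Cooley, Del Giudice, Kang and Sprüssel [4] used for the cohomology of non-uniform binomial complexes. They take an offending cochain of smallest support, show that this support is *traversable*, and count traversable supports by a search process. The inequality of Meshulam and Wallach then provides many cells that must be absent. Since supports are counted rather than cochains, the group $R$ may be arbitrary.

For Theorem 1.3(a) we run such a search in $d+1$ of the designs and use the last design to eliminate the supports found. For large supports, in both theorems, we encode the zero set of $\delta f$ by a short list of cells. Here we use lattice arguments in the spirit of Hoffman, Kahle and Paquette [9] and Łuczak and Peled [19].

The main new step concerns links. We show that nearly maximal entropy passes from a design to the link of a vertex (Lemma 5.3). Hence a given link obeys exponential tail bounds outside an event of probability $O(n^{-c})$. This is too weak for a union bound over links. However, the designs are independent, so whp each link is exceptional in only boundedly many of them.

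To pass from links to the whole complex we use a version of the fat faces of Kaufman, Kazhdan and Lubotzky [10] and Evra and Kaufman [6], arranged so that no constant factor is lost. The use of enumeration to bound probabilities in random designs goes back to [18] and Kwan [14].

### 1.5. Outline of the paper

Section 2 contains preliminaries. In Section 3 we state three auxiliary results and deduce Theorem 1.1 and Corollary 1.2. The first two are proved in Sections 4–6. Theorem 1.3 is proved in Section 7, and Section 8 discusses open problems. Standard arguments, including the proof of the third auxiliary result, are given in Appendix A.

## 2. Preliminaries

The letter $C$ denotes positive constants depending only on $d$. We assume that $n$ is large.

### 2.1. Cochains and links

A design in $X^m$ has $M=M_m=\Theta(n^m)$ cells, where $M\le n^m$. There are $N=(m+1)M$ walls and $nM$ cells. Two walls lie in at most one common cell.

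Let $\Gamma$ be the group of vertex permutations, required in the Latin type to preserve each part. It acts transitively on the cells. A random design is *invariant* if its distribution is preserved by $\Gamma$.

The link $X_\rho$ of a simplex $\rho$ is a copy of $X^{d-|\rho|}$, and $(L_i)_\rho$ is an invariant random design in it. In particular, if $\rho$ is a hinge then $(L_i)_\rho$ is a uniformly random perfect matching. For a cochain $g$ on $X_\rho$ put
$$\Delta_\rho(g):=\sum_{i=1}^k|D(g)\cap(L_i)_\rho|,\qquad \Delta:=\Delta_\emptyset .$$
A cochain $f$ is *minimal* if $\|f\|=\|[f]\|$.

**Lemma 2.1 ([22, 5]).** *Every cochain $f$ on $X^m$ satisfies $|D(f)|\ge2^{-m-1}n\|[f]\|$. In the Steiner type, $h(X;R)=(1+o(1))n/(d+1)$.*

The version for arbitrary $R$ is justified in Appendix A.1.

### 2.2. Lattices of boundaries

For a set $P$ of cells of $X^m$, let $\langle P\rangle\subseteq\mathbb Z^N$ be the lattice generated by their boundaries. Let $\mathrm{cl}(P)$ be the set of cells whose boundary lies in $\langle P\rangle$.

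**Lemma 2.2.** *Let $P$ be a set of cells.*

*(a) If $P\cap D(f)=\emptyset$, then $\mathrm{cl}(P)\cap D(f)=\emptyset$.*

*(b) Some subset of $P$ of size at most $CM$ generates $\langle P\rangle$.*

*(c) The torsion subgroup of $\mathbb Z^N/\langle P\rangle$ has order at most $(m+1)^{N/2}$.*

*Proof.* Part (a) holds because $f$ defines a homomorphism $\mathbb Z^N\to R$.

For (b) and (c), go through the cells of $P$ and keep those that enlarge the lattice. At most $N$ steps raise the rank, and each multiplies the covolume by at most $\sqrt{m+1}$. Every other step at least halves the covolume, which is always at least $1$. This gives (b). The order in (c) is the index of $\langle P\rangle$ in its saturation, and so is at most its covolume. ∎

## 3. Expansion Theorem: proof of Theorem 1.1

### 3.1. Splitting a support

Let $f$ be a cochain on $X^m$, where $m\ge1$, with support $S$ of size $s$. Let $0<\theta<1$.

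Put $F_m:=S$. For $j=m-1,\dots,0$, let $F_j$ consist of the simplices with $j$ vertices that lie in at least $\theta_jn$ members of $F_{j+1}$, where $\theta_j:=\theta^{2^{m-1-j}}$. The members of $F_0\cup\dots\cup F_m$ are called *fat*. A cell is *irregular* if it contains two fat simplices whose intersection is not fat.

For each $\sigma\in S$ choose an inclusion-minimal fat subset of $\sigma$, called its *core*. For a core $\rho$, define a cochain $g_\rho$ on the link of $\rho$ as follows: $g_\rho(\kappa)=f(\rho\kappa)$ if $\rho\cup\kappa$ lies in $S$ and has core $\rho$, and $g_\rho(\kappa)=0$ otherwise. For a cell $\tau$, let $\nu(\tau)$ be the number of cores $\rho\subseteq\tau$ with $\tau\setminus\rho\in D(g_\rho)$.

**Lemma 3.1.** *The following hold.*

*(a) $|F_j|\,n^{m-j}\le m!\,\theta^{1-2^{m-j}}s$ for all $j$.*

*(b) There are vertex sets $U_\kappa$ in the links of the hinges $\kappa$ such that*
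$$\sum_\kappa|U_\kappa|\le C\theta^{-2^m}s,\qquad\sum_\kappa|U_\kappa|^2\le C\theta ns,$$
*and every irregular cell has the form $\kappa\cup\{u,u'\}$ with $u,u'\in U_\kappa$. In particular, at most $C\theta ns$ cells are irregular.*

*(c) We always have $\nu(\tau)\le m+1$. If all members of $S$ in $\tau$ have the same core, then $\nu(\tau)=\mathbf 1\{\tau\in D(f)\}$. This applies whenever $\tau$ is not irregular.*

*(d) If $f$ is minimal, then so is every $g_\rho$.*

### 3.2. Properties of the links

**Lemma 3.2.** *For every $\xi>0$ and all sufficiently large $k$, whp the following holds. For every simplex $\rho$ with $|\rho|\le d$ and every cochain $g$ on $X_\rho$, over any abelian group,*
$$\Delta_\rho(g)\ge\frac kn|D(g)|-2\xi kM_{d-|\rho|}.$$

**Lemma 3.3.** *For every $\xi>0$ and all sufficiently large $k$, whp the following hold.*

*(a) For every hinge $\kappa$, every vertex set $U$ in $X_\kappa$ spans at most $18k|U|^2/n+\xi k|U|$ edges of $(L_1)_\kappa,\dots,(L_k)_\kappa$, counted with multiplicity.*

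*(b) Every wall lies in at least $k-d$ distinct cells of $Y_k$.*

### 3.3. Proof of Theorem 1.1 and Corollary 1.2

For the upper bound, let $f$ attain $h(X;R)$. The average of $|D(\pi f)\cap Y_k|$ over $\pi\in\Gamma$ is $|D(f)||Y_k|/(nM)\le k|D(f)|/n$, and $\|[\pi f]\|=\|[f]\|$.

For the lower bound, let $\theta$ be small in terms of $d$ and $\eta$, and put $\xi:=\theta^{2^d+1}$. Let $k\ge d/\theta$ be large enough for Lemmas 3.2 and 3.3, and assume their conclusions. Let $f$ be minimal, with support of size $s$.

By Lemmas 3.1(b) and 3.3(a), the designs contain at most $C\theta ks$ irregular cells in total. By Lemma 3.1(a), the sum of $\xi M_{d-|\rho|}$ over all cores is at most $C\theta s$. We now apply Lemma 3.1(c), then Lemma 3.2, and then Lemma 3.1(b),(c):
$$\Delta(f)\ \ge\ \sum_\rho\Delta_\rho(g_\rho)-C\theta ks\ \ge\ \frac kn\sum_\rho|D(g_\rho)|-C\theta ks\ \ge\ \frac kn|D(f)|-C\theta ks.$$

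Every cell of $D(f)$ contains a wall of the support. Lemma 3.3(b) therefore gives $|D(f)\cap Y_k|\ge\Delta(f)-ds$. Since $s\le2^{d+1}|D(f)|/n$ by Lemma 2.1,
$$|D(f)\cap Y_k|\ge(1-C\theta)\frac kn|D(f)|.$$
This proves the theorem.

In particular, whp $H^{d-1}(Y_k;R)=0$ for all $R$, so $H_{d-1}(Y_k;\mathbb Z)=0$ by the universal coefficient theorem. The complex $Y_k$ has the same $(d-1)$-skeleton as $X$, so it is $(d-2)$-connected. For $d\ge3$, the Hurewicz theorem shows that it is $(d-1)$-connected, and hence a wedge of $d$-spheres up to homotopy. ∎

## 4. Cores: proof of Lemma 3.1

(a) Double counting gives $\theta_jn|F_j|\le(j+1)|F_{j+1}|$, and we iterate this inequality.

(b) For $1\le j\le m$, let $U_\kappa^j$ consist of those vertices $u$ in the link of $\kappa$ for which some non-fat $\iota\subseteq\kappa$ satisfies $\iota\cup\{u\}\in F_j$. Let $U_\kappa:=\bigcup_jU^j_\kappa$. Then
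$$|U_\kappa^j|\le2^m\theta^{2^{m-j}}n,\qquad\sum_\kappa|U_\kappa^j|\le C|F_j|n^{m-j}\le C\theta^{1-2^{m-j}}s.$$
For $j'\le j$ it follows that $\sum_\kappa|U_\kappa^{j'}||U_\kappa^j|\le C\theta ns$. Both estimates follow by summing over the indices.

Suppose that a cell $\tau$ contains fat simplices $\rho,\rho'$ whose intersection is not fat. Add the vertices of $\rho\setminus\rho'$ to $\rho\cap\rho'$ one at a time. At some step a vertex $u\in\rho\setminus\rho'$ turns a non-fat subset of $\rho$ into a fat one. In the same way we find $u'\in\rho'\setminus\rho$. Then $u,u'\in U_\kappa$ for $\kappa=\tau\setminus\{u,u'\}$.

(c) Each core counted by $\nu(\tau)$ is the core of a wall of $\tau$, so $\nu(\tau)\le m+1$. If all members of $S$ in $\tau$ have core $\rho$, then $\delta f(\tau)=\pm\delta g_\rho(\tau\setminus\rho)$, and no other core contributes. Finally, distinct cores have a non-fat intersection, by their minimality.

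(d) Suppose that $\|g_\rho+\delta\psi\|<\|g_\rho\|$. Define $\psi'$ by $\psi'(\rho\kappa)=\psi(\kappa)$, and let it vanish on simplices not containing $\rho$. Then $\delta\psi'$ is supported on walls containing $\rho$, where it agrees with $\pm\delta\psi$. Hence one of $f\pm\delta\psi'$ has smaller support than $f$. ∎

## 5. Links of a random design

Put $\Phi_m:=M_m(\log n-m)$. For a function $w$ on the cells, let $\bar w(\sigma)$ be its average over the cells containing the wall $\sigma$.

We need two counting results. They are versions of those in [15, 20] and [12, 13] with explicit error terms, and are proved in Appendices A.3 and A.4.

**Lemma 5.1.** *Let $P$ be a partial design in $X^m$, where $m\ge1$, and let $w$ take values in $[0,1]$. Then*
$$\sum_{\Lambda\supseteq P}\ \prod_{\tau\in\Lambda\setminus P}w(\tau)\le e^{O(n^{m-1/(4m)})}\Big(\frac n{e^m}\Big)^{M-|P|}\prod_\sigma\big(\bar w(\sigma)+n^{-1/2}\big)^{1/(m+1)},$$
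*where $\Lambda$ ranges over designs and $\sigma$ over the walls not covered by $P$.*

**Lemma 5.2.** *There is $a\in(0,1/(4d))$ such that $X$ has at least $\exp(\Phi_d-O(n^{d-a}))$ designs.*

Thus a uniformly random design has entropy close to $\Phi_d$. The next lemma transfers this to links. Shearer's inequality would not suffice here, since it loses a constant for every cell of the link.

**Lemma 5.3.** *Let $m\ge2$ and $0<a\le1/(4m)$. Let $L$ be an invariant random design in $X^m$ with entropy $H(L)\ge\Phi_m-O(n^{m-a})$. Then every vertex $x$ satisfies*
$$H(L_x)\ge\Phi_{m-1}-O(n^{m-1-a/3}).$$

*Proof.* Let $W$ be a set of $r=\lceil n^{1-a/2}\rceil$ vertices in the $\Gamma$-orbit of $x$. Put $t:=rM_{m-1}/M=\Theta(n^{-a/2})$, and let $P$ be the set of cells of $L$ that meet $W$. Two vertices lie in $O(n^{m-2})$ common cells of $L$, so $|P|=(t+O(t^2))M$.

Call a cell *free* if none of its walls is covered by $P$. The $(t+O(t^2))nM$ cells that meet $W$ are not free.

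Call a wall *special* if it avoids $W$ and is covered by $P$. There are $(t+O(t^2))M$ special walls, and each lies in at least $n-r$ cells avoiding $W$. A hinge $\kappa$ lies in at most $r$ special walls, since for each $y\in W$ at most one cell of $L$ contains $\kappa\cup\{y\}$. So only $O(n^{m-1}r^2)=O(t^2nM)$ cells contain two special walls. By inclusion–exclusion, at most $(1-2t+O(t^2))nM$ cells are free.

Apply Lemma 5.1 with $w$ the indicator of the free cells. The average of $\bar w$ over the uncovered walls is at most $1-t+O(t^2)$. By concavity of the logarithm,
$$H(L\mid P)\le(1-t)M(\log n-m)-tM+O(n^{m-a}\log n).$$
The links of the vertices in $W$ determine $P$, and they all have the same entropy. Therefore
$$rH(L_x)\ge H(P)=H(L)-H(L\mid P)\ge tM(\log n-m+1)-O(n^{m-a}\log n).$$
Dividing by $r$ proves the lemma. ∎

**Proposition 5.4.** *There is $c\in(0,1/5)$, depending only on $d$, with the following property. Let $\rho$ be a simplex with $m:=d-|\rho|\ge1$, and let $L:=(L_1)_\rho$. There is a family of designs in $X_\rho$, called* tame, *such that $L$ is tame with probability $1-O(n^{-c})$. Moreover, for all $P$ and $w$ as in Lemma 5.1, the quantity*
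$$\mathbb E\Big[\mathbf 1\{L\text{ tame},\,P\subseteq L\}\prod_{\tau\in L\setminus P}w(\tau)\Big]$$
*is bounded above by each of*
$$e^{O(n^{m-c})}(e^m/n)^{|P|}\prod_{\sigma\text{ uncovered}}\big(\bar w(\sigma)+n^{-1/2}\big)^{1/(m+1)},\tag{1}$$
$$e^{O(n^{m-c})}(e^{m+1}/n)^{|P|}\exp\Big(-\frac1n\sum_\tau(1-w(\tau))\Big).\tag{2}$$

*Proof.* Put $c:=3^{-d-1}a$, with $a$ as in Lemma 5.2. Repeated use of Lemma 5.3 gives $H(L)\ge\Phi_m-O(n^{m-3c})$. Let $Q$ be the number of designs in $X_\rho$. Since $H(L)\le\log Q$, Lemma 5.1 shows that $\log Q=\Phi_m+O(n^{m-3c})$.

Let $Z(\Lambda):=\log(Q\,\mathbb P(L=\Lambda))$. Then $\mathbb EZ(L)=\log Q-H(L)=O(n^{m-3c})$. The negative part of $Z(L)$ has expectation at most $\mathbb Ee^{-Z(L)}\le1$. Call $\Lambda$ tame if $Z(\Lambda)\le n^{m-c}$. Markov's inequality shows that $L$ is tame with probability $1-O(n^{-c})$.

Each tame design has probability at most $\exp(-\Phi_m+O(n^{m-c}))$, so Lemma 5.1 gives (1). To obtain (2), use $z\le e^{z-1}$ and the fact that $P$ covers $(m+1)|P|$ walls. ∎

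Taking $w\equiv1$ in (2), we obtain for every set $B$ of cells and every integer $t\ge1$
$$\mathbb P(L\text{ tame},\ |L\cap B|\ge t)\le e^{O(n^{m-c})}\Big(\frac{e^{m+2}|B|}{tn}\Big)^t.\tag{3}$$

## 6. All coefficient groups: proof of Lemma 3.2

If $|\rho|=d$, then $\Delta_\rho(g)=k|D(g)|/n$. So let $m:=d-|\rho|\ge1$.

Put $k_1:=\lceil d/c\rceil$. By independence, the probability that at least $k_1$ of the designs $(L_i)_\rho$ are not tame is $O(n^{-d})$. Whp this happens for none of the $O(n^{d-1})$ simplices $\rho$. Discarding $k_1$ designs costs at most $k_1M\le\xi kM$ in the required inequality.

Fix $\rho$ and $I\subseteq[k]$, and write $L_i$ for $(L_i)_\rho$. It suffices to bound by $e^{-M}$ the probability that all $L_i$ with $i\in I$ are tame and that some $g$ satisfies
$$\sum_{i\in I}|L_i\cap D(g)|<|I|\frac{|D(g)|}n-\xi kM.\tag{4}$$

Given such a $g$, apply Lemma 2.2(b) to the cells of these designs that lie outside $D(g)$. We obtain sets $P_i\subseteq L_i\setminus D(g)$, of total size $t\le CM$, whose union has all these cells in its closure. Let $D'$ be the complement of this closure. Then $D'\supseteq D(g)$ by Lemma 2.2(a), and $L_i\cap D'=L_i\cap D(g)$. So (4) also holds for $D'$, which depends only on the sets $P_i$.

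Now fix the sets $P_i$ and put $y:=|D'|/n\le M$. Let $w=e^{-\xi}$ on $D'$ and $w=1$ elsewhere. By (2), independence and Markov's inequality, the probability that the $L_i$ are tame, contain the $P_i$, and satisfy (4) for $D'$ is at most
$$e^{o(M)}\Big(\frac{e^{m+1}}n\Big)^t\exp\big(|I|y(\xi-1+e^{-\xi})-\xi^2kM\big)\le\Big(\frac{e^{m+1}}n\Big)^te^{-\xi^2kM/2+o(M)}.$$
Furthermore,
$$\sum_{t\le CM}\binom{knM}t\Big(\frac{e^{m+1}}n\Big)^t\le e^{CM\log k}.$$
The total probability is therefore at most $e^{-M}$ when $k$ is large. ∎

## 7. Critical number of designs: proof of Theorem 1.3

In Sections 7.1 and 7.2 we have $k=d+2$. We work in a fixed link $X_\rho\cong X^m$ with $m\ge1$, and omit $\rho$ from the notation. Note that $k\ge m+2$. Let $Y':=L_1\cup\dots\cup L_{m+1}$.

### 7.1. Large supports

The following lemma is analogous to results of Mészáros [21] on other random $2$-complexes, which were proved using graph limits.

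**Lemma 7.1.** *Fix a prime $p$. With probability $1-O(n^{-c})$, the space of $\mathbb F_p$-cochains $f$ with $D(f)\cap Y'=\emptyset$ has dimension at most $n^{m-c/2}$.*

*Proof.* Let $z_f(\sigma)$ be the proportion of cells containing $\sigma$ on which $\delta f$ vanishes. Apply (1) with $P=\emptyset$ to each of the $m+1$ designs. The expected number of cochains in question, on the event that all these designs are tame, is at most
$$e^{O(n^{m-c})}\sum_f\prod_\sigma\big(z_f(\sigma)+n^{-1/2}\big).\tag{5}$$

The equation $\delta f(\sigma\cup\{x\})=0$ can be written as $f(\sigma)=\varphi_x(\sigma)$, where $\varphi_x(\sigma)$ is a signed sum of values of $f$ on walls containing $x$. For a vertex set $W$ and $r\in\mathbb F_p$, put
$$\hat z(\sigma,r):=n^{-1/2}\,\big|\{x\in W:\ \sigma\cup\{x\}\text{ is a cell and }\varphi_x(\sigma)=r\}\big|.$$
Sample each vertex with probability $n^{-1/2}$. By Chernoff's bound, for every $f$ there is a set $W$ of size $O(\sqrt n)$ such that for all $\sigma$
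$$z_f(\sigma)\le\hat z(\sigma,f(\sigma))+n^{-1/5},\qquad\sum_r\hat z(\sigma,r)\le1+n^{-1/5}.$$

The function $\hat z$ is determined by $W$ and the values of $f$ on the walls meeting $W$. So there are $\exp(O(n^{m-1/2}\log n))$ possibilities for it. The cochains corresponding to one such function contribute at most
$$\prod_\sigma\sum_r\big(\hat z(\sigma,r)+2n^{-1/5}\big)\le\big(1+(2p+1)n^{-1/5}\big)^N$$
to the sum in (5). Hence (5) is $e^{O(n^{m-c})}$, and Markov's inequality completes the proof. ∎

**Lemma 7.2.** *For every $\mu_0>0$ there is $\varepsilon>0$ such that, with probability $1-O(n^{-c})$, every cochain $f$ with $\|[f]\|\ge\mu_0n^m$, over any abelian group, satisfies $\Delta(f)\ge\varepsilon n^m$.*

*Proof.* Choose $\zeta>0$ small, then $q$ large, and then $\varepsilon<\zeta$ small. Fix $Y'$ satisfying Lemma 7.1 for all primes $p\le q$, and let $L:=L_{m+2}$.

Suppose that $f$ violates the lemma. Put $E:=Y'\cap D(f)$ and $A:=\mathbb Z^N/\langle Y'\setminus E\rangle$. Then $\dim A/pA\le2\varepsilon n^m$ for all $p\le q$.

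We claim that the subgroup of $A$ generated by the boundaries of $L\setminus D(f)$ is generated by at most $\zeta n^m$ of them. First take a maximal subset $T_0$ of these boundaries that is linearly independent in $A$. Its size is at most $\dim A/2A$. The remaining boundaries generate a finite subgroup $B$ of $A':=A/\langle T_0\rangle$, and $|B|\le(m+1)^{N/2}$ by Lemma 2.2(c).

For each prime $p$, choose $r_p:=\dim B/pB$ of the boundaries spanning $B/pB$. Together these generate $B$. We have $r_p\le\dim A'/pA'\le\dim A/pA$, and $\sum_{p>q}r_p\le\log|B|/\log q$. So the total number chosen is at most
$$2(q+1)\varepsilon n^m+Cn^m/\log q\le\zeta n^m,$$
which proves the claim.

Let $T\subseteq L$ be the chosen cells, and put $P:=T\cup(L\cap D(f))$ and $Z:=\mathrm{cl}((Y'\setminus E)\cup T)$. Then $|P|\le2\zeta n^m$ and $L\setminus P\subseteq Z$. By Lemmas 2.1 and 2.2(a), at least $2^{-m-1}\mu_0n^{m+1}$ cells lie outside $Z$.

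For fixed $E,T,P$ with this last property, apply (2) with $w=\mathbf 1_Z$. The probability that $L$ is tame, contains $P$ and satisfies $L\setminus P\subseteq Z$ is at most
$$(e^{m+1}/n)^{|P|}\exp\big(-(2^{-m-1}\mu_0-o(1))n^m\big).$$
The sum of $(e^{m+1}/n)^{|P|}$ over all choices of $E$, $P$ and $T\subseteq P$ is at most $\exp(C\zeta\log(1/\zeta)n^m)$. For small $\zeta$ the total is exponentially small. ∎

### 7.2. Traversable supports

Call two walls *adjacent* if they lie in a common cell of $Y'$. A wall is adjacent to at most $m(m+1)$ others. Following [4], a set of walls is *traversable* if it is connected under adjacency. The *components* of a set of walls are its maximal traversable subsets. A set of walls is *closed* if no cell of $Y'$ contains exactly one of its members.

**Lemma 7.3.** *(a) Let $0<\eta<1$ and $s=\mu n^m$ with $\mu\le1$. Given $Y'$, at most $C^s\mu^{-\eta s}$ sets of $s$ walls have at most $\eta s$ components.*

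*(b) For fixed $\ell$, the expected number of non-empty closed traversable sets of at most $\ell$ walls is $O(1)$.*

*Proof.* (a) Choose a root in each component, in at most $(eN/(\eta s))^{\eta s}\le C^s\mu^{-\eta s}$ ways. Then run a breadth-first search from the roots. For each wall visited, record which of its neighbours belong to the set. There are at most $2^{m(m+1)s}$ such records, and the roots and the record determine the set.

(b) Let $x_1,\dots,x_v$ be distinct vertices, where $v$ is bounded. Call a pair $(j,i)$ with $i\le m+1$ a *hit* if $x_j$ forms a cell of $L_i$ with $m$ earlier vertices.

By invariance we may write $L_i=\pi_iL_i'$, where the $\pi_i\in\Gamma$ are uniform and independent of each other and of the $L_i'$. Reveal the $L_i'$, and then the preimages $\pi_i^{-1}(x_j)$ in order of increasing $j$. Each pair is a hit with conditional probability $O(1/n)$. Hence the expected number of sequences of length $v$ with at least $v$ hits is $O(1)$.

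Now list the $v$ vertices of a closed traversable set in the order in which a search finds them. Each vertex after the first $m$ gives a hit. The last vertex lies in some wall $\sigma$ of the set. By closedness, the cell of each $L_i$ containing $\sigma$, for $i\le m+1$, uses only listed vertices. So the last vertex gives $m+1$ hits, and there are at least $(v-m-1)+(m+1)=v$ hits in total. Each sequence arises from $O(1)$ sets of walls. ∎

**Proposition 7.4.** *For each $1\le m\le d$ there are $\varepsilon_m,b_m>0$ such that, with probability $1-O(n^{-b_m})$, every cochain $f$ on the given link $X^m$, over any abelian group, satisfies*
$$\Delta(f)\ge\varepsilon_m\|[f]\|-n^{m-b_m}.$$

The case $m=d$ gives Theorem 1.3(a), because $\Delta(f)\le(d+2)|D(f)\cap Y_{d+2}|$.

*Proof.* We use induction on $m$. Let $\varepsilon'\le1$ and $b'\le c$ be positive constants that work in all smaller positive dimensions, and put $b_m:=b'/4$. Define
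$$\beta:=\frac{\varepsilon'}{2+2(m+1)k},\qquad\gamma:=\frac\beta{2(m+1)},\qquad\eta:=\frac\gamma{2^{m+1}},\qquad\ell:=\lceil3/\eta\rceil.$$
Choose $\mu_0$ sufficiently small, and then $\varepsilon_m$ sufficiently small.

For arbitrary families $F_0,\dots,F_{m-1}$ of simplices with $0,\dots,m-1$ vertices, let $J$ be the set of cells containing two members of their union whose intersection is not in the union. With probability $1-O(n^{-b_m})$ all of the following hold.

(i) All $k$ designs are tame, and the conclusion of Lemma 7.2 holds.

(ii) For each $1\le j<m$, the inductive statement fails in the links of at most $n^{j-b'/2}$ simplices with $j$ vertices.

(iii) Every such set $J$ satisfies $|L_i\cap J|\le e^{m+3}|J|/n+n^{m-c/2}$ for all $i$.

(iv) There are at most $\sqrt n$ non-empty closed traversable sets of at most $\ell$ walls.

Indeed, (ii) and (iv) follow from Markov's inequality, using the induction hypothesis and Lemma 7.3(b). Property (iii) follows from (3), since there are only $2^{O(n^{m-1})}$ sets $J$.

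Suppose that $f$ is a counterexample. We may assume that it is minimal. Let $S$ be its support, and write $s=|S|=\mu n^m$. Then $\Delta(f)<\varepsilon_ms$ and $s\ge n^{m-b_m}$, and $\mu\le\mu_0$ by (i). Apply the construction of Section 3.1 with $\theta:=\mu^{2^{-m}}$. Lemma 3.1(a) gives $|F_0|\le m!\,\theta<1$, so the empty set is not fat.

*Step 1: many walls are their own core.* Let $S^0$ be the set of members of $S$ with no fat proper subset. The cores of the other members have between $1$ and $m-1$ vertices. By Lemma 3.1(d) and (ii),
$$\sum_\rho\Delta_\rho(g_\rho)\ge\varepsilon'(s-|S^0|)-O(n^{m-b'/2}),$$
where the sum is over the cores, and the error term is $o(s)$.

The set $J$ defined by the fat families consists of irregular cells, so $|J|\le C\theta ns$. If a cell lies outside $J$ and contains no member of $S^0$, then all its members of $S$ have the same core. Hence Lemma 3.1(c) and (iii) give
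$$\sum_\rho\Delta_\rho(g_\rho)\le(m+1)\big(\Delta(f)+k|S^0|+C\theta s+o(s)\big).$$
Comparing the two bounds, we obtain $|S^0|\ge\beta s$.

*Step 2: the support has few components.* At most $\Delta(f)$ components of $S$ have a wall in a cell of $Y'\cap D(f)$. All other components are closed, since a cell with exactly one wall in $S$ belongs to $D(f)$. By (iv), the number of components is at most $\varepsilon_ms+s/\ell+\sqrt n\le\eta s$.

*Step 3: the last design.* Let $B(S)$ be the set of cells containing a member of $S^0$ and another member of $S$. This set depends only on $S$. The hinges of a member of $S^0$ are not fat, so $|B(S)|\le m\theta ns$.

For $\sigma\in S^0$, the cell of $L_{m+2}$ containing $\sigma$ lies in $D(f)$ or in $B(S)$. Therefore
$$|L_{m+2}\cap B(S)|\ge\frac{\beta s}{m+1}-\varepsilon_ms\ge\gamma s.$$

It remains to show that whp no set $S$ satisfies the conclusions of Steps 2 and 3. Condition on $Y'$. By Lemma 7.3(a) and (3), the probability that $L_{m+2}$ is tame and such a set of size $s$ exists is at most
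$$e^{O(n^{m-c})}\,C^s\mu^{-\eta s}\Big(\frac{e^{m+2}m\theta}\gamma\Big)^{\gamma s}\le e^{O(n^{m-c})}(C\mu^\eta)^s\le e^{-s}.$$
Here we used $\theta^\gamma=\mu^{2\eta}$, $\mu\le\mu_0$ and $s\ge n^{m-c/4}$. Summing over $s$ completes the proof. ∎

### 7.3. Too few designs: proof of Theorem 1.3(b)

We work over $\mathbb F_2$. Assume that $\varepsilon\le1$, and put $\beta:=\varepsilon/(20(d+1))$. Note that $|Y|\le N$.

Choose a set $T$ of cells whose boundaries form a basis of the span of all boundaries, such that $T\cap Y$ gives a basis for the span of the boundaries of $Y$. By Lemma 2.1, cochains modulo coboundaries correspond bijectively to assignments of values of $\delta f$ on $T$. In particular, $|T|=N-O(n^{d-1})$.

Suppose first that $|T\setminus Y|\ge\beta N$. Then at least $2^{\beta N}$ classes satisfy $D(f)\cap Y=\emptyset$. For small $\gamma'>0$, fewer than $2^{\beta N}$ cochains have support of size at most $\gamma'N$. So one of these classes has $\|[f]\|>\gamma'N$, as required.

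Otherwise, choose the values of $\delta f$ on $T$ independently, taking the value $1$ with probability $\beta$ on $T\cap Y$ and with probability $1/2$ on $T\setminus Y$. Then
$$\mathbb E|D(f)\cap Y|\le\beta N+|Y\setminus T|\le(2\beta+o(1))N=(\varepsilon/10+o(1))M.$$

For each cell $\tau$, the value $\delta f(\tau)$ is the sum of the values on the unique subset of $T$ with boundary $\partial\tau$. Hence $\tau\in D(f)$ with probability at least $(1-e^{-2})/2$, unless this subset lies in $Y$ and has fewer than $1/\beta$ cells.

This subset is connected through shared walls, because $T$ contains no non-zero cycle and $\partial\tau$ contains no smaller one. Since each wall lies in at most $d+1$ cells of $Y$, only $O(N)$ cells $\tau$ are exceptional. Thus $\mathbb E\|[f]\|\ge\mathbb E|D(f)|/n\ge0.4M$. Some $f$ therefore satisfies $\varepsilon\|[f]\|-|D(f)\cap Y|\ge\varepsilon M/4$. ∎

## 8. Concluding remarks

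### 8.1. The additive error

We do not remove the term $n^{d-b}$ from Theorem 1.3(a), and the constant $k_0$ in Theorem 1.1 is far larger than $d+2$. Our entropy estimates allow a polynomially small proportion of links to be exceptional in all $d+2$ designs. Ruling this out in high dimensions seems to require much finer information about a single link.

### 8.2. Other distributions

The proofs use only independence, invariance and the bound $H(L_i)\ge\Phi_d-O(n^{d-a})$ for some $a>0$. Both theorems therefore remain true, with constants depending on $a$, if each design is conditioned on an invariant event of probability at least $\exp(-n^{d-a})$. It would be interesting to know whether invariance alone suffices. Do randomly relabelled copies of one arbitrary design form an expander?

## Appendix A. Standard proofs

### A.1. Proof of Lemma 2.1

In the Steiner type, $|D(f)|\ge\frac{n+m}{m+1}\|[f]\|$ by [22, Proposition 3.1]. As observed in [4], the proof does not require $R$ to be finite.

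For the matching upper bound, split the vertices into $d+1$ nearly equal classes. Give a fixed non-zero value to each wall with one vertex in each of the first $d$ classes, ordered by class. Then $D(f)$ consists of the cells meeting all classes. A wall lies in at most $\lceil(n+d)/(d+1)\rceil$ of these cells, so $|D(f)|\le\lceil(n+d)/(d+1)\rceil\,\|[f]\|$.

In the Latin type we show by induction that $n\|[f]\|\le(2^{m+1}-1)|D(f)|$. The case $m=0$ is trivial. Write $X^m$ as the join of $X^{m-1}$ and a part $V$. Let $f_0$ be the restriction of $f$ to $X^{m-1}$, and put $f_x(\kappa):=f(x\kappa)$ for $x\in V$. The numbers $n_x:=\|f_0-\delta f_x\|$ sum to $|D(f)|$.

Choose $y$ with $n_y\le|D(f)|/n$. Subtracting a coboundary replaces $f_0$ by $f_0-\delta f_y$ and each $f_x$ by $f_x-f_y$. Further coboundaries make each $f_x-f_y$ minimal. Since $|D(f_x-f_y)|\le n_x+n_y$,
$$n\|[f]\|\le nn_y+(2^m-1)\sum_x(n_x+n_y)\le(2^{m+1}-1)|D(f)|.\qquad∎$$

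### A.2. Proof of Lemma 3.3

(a) A uniformly random perfect matching of $K_{n,n}$ or $K_{n+1}$ contains $t$ given edges with probability at most $(6/n)^t$. Let $|U|=u$ and $t:=\lceil18ku^2/n+\xi ku\rceil$. The probability that $U$ spans at least $t$ edges is at most
$$\Big(\frac{9ku^2}{tn}\Big)^t\le\min\Big\{\frac12,\frac{9u}{\xi n}\Big\}^{\xi ku}\le\Big(\frac u{2en}\Big)^{a\xi ku}$$
for some $a=a(\xi)>0$. There are at most $(2en/u)^u$ sets of size $u$. If $a\xi k\ge d+1$, the sum over $u$ is $O(n^{-d})$. There are only $O(n^{d-1})$ hinges.

(b) The $k$ cells containing a given wall are independent and uniform among $n$ choices. They include at least $d+1$ repetitions with probability $O(n^{-d-1})$, and there are $O(n^d)$ walls. ∎

### A.3. Proof of Lemma 5.1

We follow the entropy method of [15, 20]. Let $Z$ be the sum to be bounded, which we may assume is positive. Choose $\Lambda$ with probability proportional to its term, so that
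$$\log Z=H(\Lambda)+\mathbb E\sum_{\tau\in\Lambda\setminus P}\log w(\tau).$$
Give the uncovered walls independent uniform labels in $[0,1]$, and reveal their cells in decreasing order of label.

A wall $\sigma$ contributes to the chain rule only if it comes first among the walls of its cell. Given its label $x$, this has probability $x^m$. Its contribution, including the term $\log w$ of its cell, is then at most the expected logarithm of the total weight of the cells through $\sigma$ that are still available.

Fix $\Lambda$, and consider a cell $\tau\notin\Lambda$ through $\sigma$ with no wall covered by $P$. Its other $m$ walls lie in $m$ distinct cells of $\Lambda$, none of which contains $\sigma$. So $\tau$ is available with conditional probability $x^{m(m+1)}$. Put $W_\sigma:=n\bar w(\sigma)+\sqrt n$. By Jensen's inequality,
$$\log Z\le\sum_\sigma\int_0^1x^m\log\big(1+W_\sigma x^{m(m+1)}\big)\,dx=\frac1{m+1}\sum_\sigma\int_0^1\log(1+W_\sigma y^m)\,dy.$$
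Since $\log(1+z)\le2mz^{1/(2m)}$, the last integral equals $\log W_\sigma-m+O(n^{-1/(4m)})$. ∎

### A.4. Proof of Lemma 5.2

We follow Keevash [12], using an analysis of the random greedy process as in Bennett and Bohman [2].

Consider a partial design with $i$ cells, and put $p:=1-i/M$. Let $A$ be a non-empty set of hinges. In the Latin type we also specify a part that they all avoid, and consider only vertices of that part. Let $n_A$ be the number of vertices $x$ such that $\kappa\cup\{x\}$ is an uncovered wall for every $\kappa\in A$.

We use the following case of Keevash's existence theorems, namely [11, Theorem 1.4] for the Steiner type and [13, Theorem 1.7] for the Latin type.

**Theorem A.1 (Keevash).** *There are $h\ge d$ and $\alpha\in(0,1/(100h))$ such that the following holds for all large $n$ for which $X$ has a design. If a partial design satisfies $p\ge n^{-\alpha}$ and $n_A=(1\pm n^{-1/10})p^{|A|}n$ whenever $|A|\le h$, then it extends to a design.*

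The cited theorems allow a relative error that is a fixed power of $p$, and this form follows by decreasing $\alpha$. Their divisibility hypotheses are preserved when a partial design is removed.

Start with the empty partial design. Repeatedly add a uniformly random *free* cell, that is, one with no covered wall, for $T:=\lfloor(1-n^{-\alpha})M\rfloor$ steps. Put $\psi:=n^{-1/5}p^{-7h}\le n^{-1/10}$. We claim that whp $n_A=(1\pm\psi)p^{|A|}n$ throughout, for all $|A|\le h$.

While this holds, each uncovered wall lies in $(1\pm\psi)p^dn$ free cells. So there are $(1\pm\psi)p^{d+1}nM$ free cells. The expected change of $n_A$ in one step is therefore
$$-(1\pm5\psi)\,|A|\,p^{|A|-1}n/M.$$
In the same step $p^{|A|}n$ changes by $-|A|p^{|A|-1}n/M+O(n/M^2)$, while $\psi p^{|A|}n$ increases by at least $6h\psi p^{|A|-1}n/M$. Hence both processes
$$\pm\big(n_A-p^{|A|}n\big)-\psi p^{|A|}n,$$
stopped at the first violation of the claim, are supermartingales.

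They start at $-n^{4/5}+O(1)$, have increments $O(1)$, and have total conditional variance $O(n)$. By Freedman's inequality [7], each becomes positive with probability $\exp(-\Omega(n^{3/5}))$. A union bound over $A$ proves the claim.

Put $p_i:=1-i/M$. It follows that there are at least $\frac12\prod_{i<T}(1-n^{-1/10})p_i^{d+1}nM$ successful sequences of cells. Each extends to a design by Theorem A.1, and a design contains at most $\prod_{i<T}p_iM$ such sequences. The logarithm of the number of designs is thus at least
$$\sum_{i<T}(\log n+d\log p_i)-O(Mn^{-1/10})=\Phi_d-O(Mn^{-\alpha}\log n).$$
We may take $a:=\alpha/2$. ∎

## References

[1] J. Allsop and P. Morris. Universal probability bounds for partial Latin squares. arXiv:2606.18174.

[2] P. Bennett and T. Bohman. A natural barrier in random greedy hypergraph matching. *Combin. Probab. Comput.* 28, 2019.

[3] B. Bollobás. The isoperimetric number of random regular graphs. *European J. Combin.* 9, 1988.

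[4] O. Cooley, N. Del Giudice, M. Kang and P. Sprüssel. Phase transition in cohomology groups of non-uniform random simplicial complexes. arXiv preprint, 2020.

[5] D. Dotterrer and M. Kahle. Coboundary expanders. *J. Topol. Anal.* 4, 2012.

[6] S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. *Proc. STOC*, 2016.

[7] D. Freedman. On tail probabilities for martingales. *Ann. Probab.* 3, 1975.

[8] M. Gromov. Singularities, expanders and topology of maps. Part 2. *Geom. Funct. Anal.* 20, 2010.

[9] C. Hoffman, M. Kahle and E. Paquette. The threshold for integer homology in random $d$-complexes. *Discrete Comput. Geom.* 57, 2017.

[10] T. Kaufman, D. Kazhdan and A. Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. *Geom. Funct. Anal.* 26, 2016.

[11] P. Keevash. The existence of designs. arXiv:1401.3665.

[12] P. Keevash. Counting designs. *J. Eur. Math. Soc.* 20, 2018.

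[13] P. Keevash. The existence of designs II. arXiv:1802.05900.

[14] M. Kwan. Almost all Steiner triple systems have perfect matchings. *Proc. Lond. Math. Soc.* 121, 2020.

[15] N. Linial and Z. Luria. An upper bound on the number of high-dimensional permutations. *Combinatorica* 34, 2014.

[16] N. Linial and R. Meshulam. Homological connectivity of random 2-complexes. *Combinatorica* 26, 2006.

[17] A. Lubotzky, Z. Luria and R. Rosenthal. Random Steiner systems and bounded degree coboundary expanders of every dimension. *Discrete Comput. Geom.* 62, 2019.

[18] A. Lubotzky and R. Meshulam. Random Latin squares and 2-dimensional expanders. *Adv. Math.* 272, 2015.

[19] T. Łuczak and Y. Peled. Integral homology of random simplicial complexes. *Discrete Comput. Geom.* 59, 2018.

[20] Z. Luria. New bounds on the number of $n$-queens configurations. arXiv:1705.05225.

[21] A. Mészáros. Using dense graph limit theory to count cocycles of random simplicial complexes. arXiv:2509.06559.

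[22] R. Meshulam and N. Wallach. Homological connectivity of random $k$-dimensional complexes. *Random Structures Algorithms* 34, 2009.

[23] OpenAI. Bounded-degree coboundary expanders in every dimension. Preprint, github.com/openai/math, 2026.
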